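\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[The Morse index of harmonic two-spheres]{The Morse index of harmonic two-spheres\\ in symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
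We determine the Morse index of every harmonic map from the two-sphere to a symmetric space of compact type. The index is the rank of an explicit linear map between finite dimensional spaces of holomorphic sections. Moreover, twice the index plus the nullity depends only on the dimension of the target and on the integral of its Ricci tensor along the map. Similar formulas hold for the spectral index of harmonic two-spheres in round spheres, and for complete minimal surfaces of genus zero and finite total curvature in $\R^n$. For minimal surfaces of any genus, we halve the upper bound of Ejiri and Micallef. The proof adapts the method devised by Le Coz and Wang for mKdV multi-solitons: a recursion relation yields a factorization of the Hessian by first order operators, and Sylvester's law then gives the inertia.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

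Let $M$ be a Riemannian symmetric space of compact type. We study the harmonic map equation
\begin{equation}\label{HM}\tag{HM}
d^\nabla{*}du=0,\qquad u:S^2\to M,
\end{equation}
whose solutions are the critical points of the energy $\frac12\int|du|^2$. This equation is completely integrable. It expresses the flatness of a family of connections depending on a spectral parameter, and its solutions on $S^2$ can be written in terms of rational functions \cite{Ca67,EeWo83,Uh89}.

The Hessian of the energy at a solution $u$ is represented by the Jacobi operator. The number of its negative eigenvalues is the \emph{Morse index} $\ind(u)$, and the dimension of its kernel is the \emph{nullity} $\nul(u)$. Although the solutions have been understood for decades, their index has been computed only in special cases. Ejiri \cite{Ej83} treated the spheres of constant curvature in $S^{2m}$. Montiel and Urbano \cite{MoUr97} treated superminimal immersions in $S^4$ and $\C P^2$. The maps of index zero were studied by Burstall, Rawnsley and Salamon \cite{BuRaSa87}. For general maps, we are aware only of inequalities, such as the lower bounds of \cite{EeWo83,Ej83,MiMo88,Ol20,Ka21}.

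The purpose of this paper is to compute the index in all cases. We write $\Ric(du,du)=\sum_i\Ric(du\,e_i,du\,e_i)$, where $(e_1,e_2)$ is an orthonormal frame.

\begin{theorem}\label{thm:main}
Let $M$ be a symmetric space of compact type and let $u:S^2\to M$ be harmonic. Then
\begin{equation}\label{eq:main}
2\ind(u)+\nul(u)=\dim M+\frac1{2\pi}\int_{S^2}\Ric(du,du).
\end{equation}
Moreover, $\ind(u)$ is the rank of the linear map $\delta$ defined in \eqref{eq:delta}, for the flag attached to $u$ in Proposition~\ref{prop:flag}.
\end{theorem}

The form of the answer deserves a comment. The index can jump within a connected family of harmonic maps, so it cannot be a function of the energy alone. Formula \eqref{eq:main} says that it drops by exactly half of the increase in nullity. The map $\delta$ acts between finite dimensional spaces of holomorphic sections over $\C P^1$, so both numbers are obtained by linear algebra from the rational data of $u$.

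A nonconstant harmonic map $u:S^2\to S^n$ satisfies $\int|du|^2=8\pi d$ for a positive integer $d$, called its \emph{degree}. It is linearly full in an even dimensional subsphere \cite{Ca67,Ba75}.

\begin{corollary}\label{cor:examples}
\begin{enumerate}
\item[(i)] If $u:S^2\to S^{2m}$ is harmonic, linearly full and of degree $d$, then $\nul(u)\geq 4d+2m^2$ and
\[
\ind(u)=(m-1)(4d-m)-\tfrac12\left(\nul(u)-4d-2m^2\right).
\]
\item[(ii)] Let $u:S^2\to\C P^2$ be harmonic, and neither holomorphic nor antiholomorphic. If its energy is $\mathcal E$ times that of a projective line, then $\ind(u)=2\mathcal E-2$.
\end{enumerate}
\end{corollary}

By a theorem of Fern\'andez \cite{Fe12}, the number $4d+2m^2$ is the real dimension of the space of maps considered in (i). For $d=m(m+1)/2$, the value $(m-1)(4d-m)=m(m-1)(2m+1)$ is the index found in \cite{Ej83}. For unbranched maps, the index in (ii) and in the case $m=2$ of (i) was obtained in \cite{MoUr97}.

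A map $u:S^2\to S^n$ has a second index. The \emph{spectral index} $\ind_S(u)$ and the \emph{spectral nullity} $\nul_S(u)$ are those of the scalar operator $-\Delta-|du|^2$. They count the Laplace eigenvalues of the induced metric which are respectively below $2$ and equal to $2$. Lower bounds for $\ind_S$ are a key step in the sharp isoperimetric inequalities for all Laplace eigenvalues on the sphere \cite{KNPP21} and on the projective plane \cite{Ka21}. Ejiri \cite{Ej98} proved that $\ind_S\geq d+1$ when $d>1$, and Karpukhin \cite{Ka21} that $\ind_S\geq 2d+2-\nul_S$. We find the exact relation.

\begin{theorem}\label{thm:spectral}
Every harmonic map $u:S^2\to S^n$ of degree $d\geq1$ satisfies
\[
2\ind_S(u)+\nul_S(u)=4d+1.
\]
As $n$ and $u$ vary with $d$ fixed, the values taken by $\ind_S(u)$ are exactly the numbers $2d-m$ with $m\geq1$ and $m(m+1)/2\leq d$.
\end{theorem}

Our last result concerns minimal surfaces. Here the index is that of the area for compactly supported variations, and the nullity is the dimension of the space of bounded Jacobi fields.

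\begin{theorem}\label{thm:minimal}
Let $X$ be a complete, connected, oriented, nonflat minimal surface in $\R^n$, of genus $g$ and finite total curvature $\int|K|=2\pi\tau$. Then
\begin{gather}
\ind(X)\leq\tau+g-1,\label{eq:upper}\\
-(2n-2)g\leq 2\ind(X)+\nul(X)-(2\tau+n-2)\leq 2g.\label{eq:two-sided}
\end{gather}
In particular, $2\ind(X)+\nul(X)=2\tau+n-2$ when $g=0$.

Assume that $n=3$ and $g=0$, and write the Gauss map as $p_1/p_2$, with $p_1,p_2$ coprime polynomials of maximal degree $d$. Then $\ind(X)$ is the rank of the linear map
\begin{equation}\label{eq:wronski}
(f_1,f_2)\longmapsto f_1'p_2-f_1p_2'+p_1'f_2-p_1f_2'
\end{equation}
on pairs of complex polynomials of degree at most $d$.
\end{theorem}

The map \eqref{eq:wronski} is the differential of the Wronskian. For instance, the Gauss map $z^3$ gives index $5$ and nullity $3$, whereas $z+z^{-2}$ gives index $4$ and nullity $5$.

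In $\R^3$, the index depends only on the Gauss map \cite{Fi85}, whose degree is $d=\tau/2$. Montiel and Ros \cite{MoRo91} and Ejiri and Kotani \cite{EjKo93} described the nullity algebraically, and the generic index in genus zero is known to be $2d-1$; see also \cite{Na93}. Theorem~\ref{thm:minimal} covers the nongeneric surfaces and all codimensions. The earlier upper bounds known to us are $7.7\,d$ in $\R^3$, due to Tysk \cite{Ty87}, and $2\tau+2g-2$ in $\R^n$ (one unit less for $n=3$), due to Ejiri and Micallef \cite{EjMi08}. The bound \eqref{eq:upper} is half of the latter, and it is attained by the generic surface of genus zero in $\R^3$. For lower bounds which do not involve the nullity, we refer to \cite{ChMa23}.

To the best of our knowledge, the three theorems are new. We stress that in positive genus we obtain only inequalities, and that we do not treat general harmonic maps from such surfaces.

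Our strategy comes from the stability theory of solitons. Le Coz and Wang \cite{LeWa21}, extending work of Neves and Lopes \cite{NeLo06}, computed the inertia of the Hessians attached to the $N$-solitons of the modified Korteweg--de Vries equation. They use the recursion relation of the hierarchy to show that first order Darboux operators carry the Hessian at each soliton to an operator with constant coefficients. The Hessian is then nonnegative on a subspace of finite codimension, and an explicit vector decides the remaining direction. We follow the same plan. The Darboux operators become Cauchy--Riemann operators, the constant coefficient operator is the Laplacian on $\C^N$-valued functions, and the remaining directions are supplied by the Riemann--Roch theorem.

Several geometric ingredients are also borrowed. The complex form of the second variation, and the use of holomorphic sections as negative directions, go back to \cite{EeWo83,Mi84,MiMo88}. Bounding the index from above by solving a $\db$-equation is the idea of \cite{EjMi08}. Our flags are the pairs of subbundles of Erdem and Wood \cite{ErWo83}, and their construction from a harmonic sphere rests on the work of Uhlenbeck \cite{Uh89} and Segal \cite{Se89}. What we add is a single factorization which gives the upper and the lower bounds together, and the observation that these bounds meet in genus zero.

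The argument is organized as follows. Section~\ref{sec:prelim} recalls Sylvester's law and puts the Jacobi operators in a common form. In Section~\ref{sec:recursion}, the recursion relation is used to place the bundle of variations in the middle of a three-term splitting of a trivial bundle. Section~\ref{sec:spectral} contains the factorization and the computation of the inertia for any such splitting. The theorems are deduced in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\Sigma$ is a closed connected Riemann surface of genus $g$ with a conformal metric. We denote by $\Gamma(E)$ the smooth sections of a bundle $E$, and by $\|\cdot\|$ the $L^2$ norm. On $1$-forms this norm is conformally invariant, and the types $(1,0)$ and $(0,1)$ are orthogonal. By Stokes' formula, every smooth $\sigma:\Sigma\to\C^N$ satisfies
\begin{equation}\label{eq:stokes}
\|\partial\sigma\|^2=\|\db\sigma\|^2=\tfrac12\langle-\Delta\sigma,\sigma\rangle .
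\end{equation}

\subsection{Inertia}

Let $E$ be a Hermitian bundle over $\Sigma$ with a unitary connection $\nabla$, and let $\mathcal V$ be a smooth Hermitian endomorphism of $E$. We set
\[
L=\nabla^*\nabla-\mathcal V,\qquad I(s,t)=\langle Ls,t\rangle,\qquad I(s)=I(s,s).
\]
The operator $L$ has discrete spectrum and smooth eigensections. Its \emph{inertia} is the pair $(\ind L,\nul L)$. Real operators will always be complexified, which leaves their inertia unchanged. We use Sylvester's law in the following form.

\begin{lemma}\label{lem:sylvester}
If $I$ is negative definite on a subspace of $\Gamma(E)$ of dimension $k$, then $\ind L\geq k$. If $I\geq0$ on a subspace $\mathcal P\subset\Gamma(E)$ of finite codimension, then
\[
\ind L\leq\codim\mathcal P-\nul L+\dim(\mathcal P\cap\ker L).
\]
\end{lemma}

\begin{proof}
The first claim is the min-max principle. For the second, observe that $I\geq0$ on $\mathcal P+\ker L$. This space therefore meets the span of the negative eigensections only at $0$, and its codimension is the right-hand side of the inequality.
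\end{proof}

\subsection{Holomorphic bundles}

For a holomorphic bundle $F$ over $\Sigma$, let $h^0(F)$ and $h^1(F)$ be the dimensions of the kernel and of the cokernel of $\db$ acting on $\Gamma(F)$. The Riemann--Roch theorem reads
\begin{equation}\label{eq:RR}
h^0(F)-h^1(F)=\deg F+(1-g)\rank F.
\end{equation}
Let $A$ be a holomorphic subbundle of $\Sigma\times\C^N$, with orthogonal projection $\pi_A$. Its holomorphic sections are constant. The quotient $\C^N/A$ has degree $-\deg A$, and the Chern--Weil formula gives
\begin{equation}\label{eq:CW}
-\deg A=\frac1{2\pi}\int_\Sigma\left|(1-\pi_A)\,\partial\pi_A\right|^2,
\end{equation}
where the norm is the Hilbert--Schmidt norm.

\subsection{Harmonic systems}\label{sec:systems}

\begin{definition}
A \emph{harmonic system} on $\Sigma$ consists of a Hermitian bundle with an orthogonal splitting $V=V_0\oplus V_1$, a unitary connection $\nabla$ preserving $V_0$ and $V_1$, and a $1$-form $\phi$ with values in the skew-Hermitian endomorphisms exchanging $V_0$ and $V_1$. We require that $\nabla+\phi$ be flat and that $d^\nabla{*}\phi=0$. The \emph{index form} of the system is
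\[
I(s)=\|\nabla s\|^2-\|\phi s\|^2,\qquad s\in\Gamma(V_1).
\]
\end{definition}

We write $\nabla=\nabla'+\nabla''$ and $\phi=\phi'+\phi''$ for the decompositions into types $(1,0)$ and $(0,1)$. The even and odd parts of the flatness condition are $F^\nabla+\phi\wedge\phi=0$ and $d^\nabla\phi=0$. Together with $d^\nabla{*}\phi=0$, the latter gives $d^\nabla\phi'=d^\nabla\phi''=0$. Hence the connection
\begin{equation}\label{eq:lax}
\nabla^\lambda=\nabla+\lambda^{-1}\phi'+\lambda\phi''
\end{equation}
is flat for every $\lambda\in\C\setminus\{0\}$. It is unitary when $|\lambda|=1$. Two classical examples will be needed.

\smallskip
\emph{The energy index.} Write $M=G/H$, with Cartan decomposition $\mathfrak g=\mathfrak h\oplus\mathfrak m$. Choose an invariant inner product on $\mathfrak g$ for which this sum is orthogonal and which induces the metric of $M$. Given $u:\Sigma\to M$, let $V_0$ and $V_1=u^*TM\otimes\C$ be the complexified pull-backs of $G\times_H\mathfrak h$ and $G\times_H\mathfrak m$. Let $\nabla$ be the canonical connection, which is the Levi-Civita connection on $V_1$, and let $\phi=\operatorname{ad}(du)$.

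Then $\nabla+\phi$ is the trivial connection on $\Sigma\times\mathfrak g^\C$, and $d^\nabla{*}\phi=0$ is the equation \eqref{HM}. The curvature tensor of $M$ satisfies $\langle R(\xi,\eta)\eta,\xi\rangle=|[\xi,\eta]|^2$. Hence $I$ is the Hessian of the energy, and $|\phi|_{V_1}|^2=\Ric(du,du)$.

\smallskip
\emph{The spectral index.} Given $u:\Sigma\to S^n\subset\R^{n+1}$, let $V_1=\C u$ and let $V_0$ be its orthogonal complement in $\Sigma\times\C^{n+1}$. Let $\nabla$ and $\phi$ be the diagonal and off-diagonal parts of the trivial connection. The condition $d^\nabla{*}\phi=0$ says that $\Delta u$ is parallel to $u$, that is, that $u$ is harmonic. We have
\[
I(fu)=\int|df|^2-|du|^2|f|^2,\qquad |\phi|_{V_1}|^2=|du|^2.
\]

\section{The Recursion Relation}\label{sec:recursion}

The goal of this section is to show that, on the sphere, every index form comes from the following finite dimensional structure.

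\begin{definition}\label{def:flag}
A \emph{flag} on $\Sigma$ is an orthogonal splitting $\Sigma\times\C^N=A\oplus E\oplus B$ into smooth subbundles such that, at the level of sections,
\begin{equation}\label{eq:flag}
\db A\subset A,\qquad \partial B\subset B,\qquad \partial A\perp B.
\end{equation}
\end{definition}

Differentiating the orthogonality relations, we deduce from \eqref{eq:flag} that
\begin{equation}\label{eq:flag2}
\db E\perp B,\qquad \partial E\perp A,\qquad \db B\perp A.
\end{equation}
In particular, $A$ and $A\oplus E$ are holomorphic subbundles. Let $\nabla=\pi_E\,d$ be the induced connection on $E$. For $s\in\Gamma(E)$, we have
\[
\db s=\nabla''s+\alpha s,\qquad \partial s=\nabla's+\beta s,\qquad\text{where}\quad \alpha s=\pi_A\db s,\quad \beta s=\pi_B\partial s .
\]
The maps $\alpha$ and $\beta$ are tensorial. The \emph{operator of the flag} is $L=\nabla^*\nabla-\mathcal V$ with $\mathcal V=\alpha^*\alpha+\beta^*\beta$, so that
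\[
I(s)=\|\nabla s\|^2-\|\alpha s\|^2-\|\beta s\|^2 .
\]
Reversing the complex structure of $\Sigma$ and exchanging $A$ with $B$ produces a flag with the same operator. We call it the \emph{mirror} flag.

A holomorphic section $\sigma$ of $\C^N/A$ has local holomorphic lifts $\hat\sigma$ with values in $\C^N$. Since $\partial A\subset A\oplus E$, the class of $d\hat\sigma$ modulo $A\oplus E$ does not depend on the lift. This defines a linear map
\begin{equation}\label{eq:delta}
\delta:H^0\big(\Sigma,\C^N/A\big)\to H^0\big(\Sigma,\Omega^1\otimes\C^N/(A\oplus E)\big),\qquad \delta\sigma=d\hat\sigma \bmod A\oplus E .
\end{equation}

\begin{proposition}\label{prop:flag}
For every harmonic system on $S^2$, there is a flag with a unitary identification $E\simeq V_1$ which preserves the connections and for which $|\alpha s|=|\phi''s|$ and $|\beta s|=|\phi's|$. In particular, the two index forms coincide and $\tr\mathcal V=|\phi|_{V_1}|^2$.
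\end{proposition}

The flag is built from the parallel transport of \eqref{eq:lax}. Fix $z_0\in S^2$. As $S^2$ is simply connected, the parallel transport $T(z,\lambda):V_{z_0}\to V_z$ is well defined. It is smooth in $z$, holomorphic in $\lambda\neq0$, and unitary for $|\lambda|=1$. The equation $\nabla^\lambda T=0$ says that the Laurent coefficients of $T=\sum_j\lambda^jT_j$ obey the \emph{recursion relation}
\begin{equation}\label{eq:recursion}
\nabla'T_j=-\phi'T_{j+1},\qquad \nabla''T_{j+1}=-\phi''T_j .
\end{equation}
The next lemma is Uhlenbeck's finiteness theorem \cite{Uh89}. We include its short proof.

\begin{lemma}\label{lem:finite}
There exists $\ell$ such that $T_j=0$ for $|j|>\ell$. Moreover, $T_j$ preserves $V_0$ and $V_1$ for even $j$, and exchanges them for odd $j$.
\end{lemma}

\begin{proof}
In a local coordinate, write $\phi=\phi_z\,dz+\phi_{\bar z}\,d\bar z$. Since $\nabla_{\bar z}\phi_z=0$, the relation \eqref{eq:recursion} gives
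\[
\nabla_{\bar z}\nabla_zT_j=\phi_z\phi_{\bar z}T_j .
\]
Thus all the $T_j$ lie in the kernel of a single elliptic operator, and this kernel is finite dimensional. By unique continuation, no nonzero element of it vanishes to infinite order at $z_0$. The order of vanishing at $z_0$ of its nonzero elements is therefore bounded by some $\ell$.

On the other hand, $T_j(z_0)=0$ for $j\neq0$. By \eqref{eq:recursion} and induction on $k$, the section $T_j$ vanishes at $z_0$ to order at least $k$ whenever $|j|\geq k$. This proves the first claim.

Let $\epsilon$ be the involution equal to $1$ on $V_0$ and to $-1$ on $V_1$. It conjugates $\nabla^\lambda$ to $\nabla^{-\lambda}$. Hence $T(z,-\lambda)=\epsilon T(z,\lambda)\epsilon$, which is the second claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flag}]
Let $\mathcal L_z$ be the space of Laurent polynomials $\sum_j\lambda^js_j$ with $s_j$ in the fiber of $V_{j\bmod 2}$ at $z$. We give it the norm $(\sum_j|s_j|^2)^{1/2}$. By Lemma~\ref{lem:finite}, multiplication by $T(z,\cdot)$ is a unitary isomorphism $\mathcal L_{z_0}\to\mathcal L_z$. It carries $d$ to $\nabla^\lambda$, and both it and its inverse $\sum_j\lambda^{-j}T_j^*$ shift degrees by at most $\ell$.

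Let $\hat A_z$, $E_z$ and $\hat B_z$ be the inverse images in $\mathcal L_{z_0}$ of the elements of $\mathcal L_z$ supported respectively in degrees $\geq2$, in degree $1$, and in degrees $\leq0$. Split also
\[
\mathcal L_{z_0}=\mathcal H_-\oplus\mathcal H\oplus\mathcal H_+,
\]
where $\mathcal H$ is supported in degrees $1-\ell,\dots,1+\ell$, and $\mathcal H_-$ and $\mathcal H_+$ in the lower and higher degrees. Then $\mathcal H_+\subset\hat A_z$ and $\mathcal H_-\subset\hat B_z$ for all $z$. It follows that
\[
\hat A_z=A_z\oplus\mathcal H_+,\qquad \hat B_z=B_z\oplus\mathcal H_-,\qquad \mathcal H=A_z\oplus E_z\oplus B_z,
\]
with $A_z=\hat A_z\cap\mathcal H$ and $B_z=\hat B_z\cap\mathcal H$. The space $\mathcal H\simeq\C^N$ is finite dimensional, and the three projections depend smoothly on $z$.

The $(0,1)$ part of $\nabla^\lambda$ is $\nabla''+\lambda\phi''$, which does not lower degrees. The $(1,0)$ part is $\nabla'+\lambda^{-1}\phi'$, which does not raise degrees and lowers them by at most one. This gives \eqref{eq:flag}. Finally, for $s\in\Gamma(V_1)$ we have
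\[
\nabla^\lambda(\lambda s)=\lambda^2\phi''s+\lambda\nabla s+\phi's .
\]
The three terms correspond to the components in $A$, $E$ and $B$, so $s\mapsto T^{-1}(\lambda s)$ is the required identification.
\end{proof}

\section{Spectral Analysis}\label{sec:spectral}

In this section we fix a flag on a surface $\Sigma$ of any genus $g$, with operator $L$. We set
\[
r=\rank E,\qquad e=\frac1{2\pi}\int_\Sigma\tr\mathcal V .
\]

\begin{proposition}\label{prop:inertia}
The inertia of $L$ satisfies
\begin{gather}
\rank\delta\leq\ind L\leq h^1(A),\label{eq:bounds1}\\
e+r-(N+r)g\leq 2\ind L+\nul L\leq e+r+(N-r)g.\label{eq:bounds2}
\end{gather}
If $g=0$, then $2\ind L+\nul L=e+r$ and $\ind L=\rank\delta$.
\end{proposition}

The proof has three steps. We factorize $L$, we read off from the factorization some subspaces on which $I$ has a sign, and we count dimensions.

\subsection{The auxiliary operators and the factorization}

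We introduce four first order operators:
\begin{align*}
D_+\sigma&=\pi_{A\oplus E}\,\partial\sigma,& D_-\sigma&=\pi_A\,\db\sigma,&&\text{for }\sigma\in\Gamma(A\oplus E),\\
\tilde D_+\sigma&=\pi_{E\oplus B}\,\db\sigma,& \tilde D_-\sigma&=\pi_B\,\partial\sigma,&&\text{for }\sigma\in\Gamma(E\oplus B).
\end{align*}
The second pair is the first pair of the mirror flag.

\begin{lemma}\label{lem:factor}
For all $\sigma,\rho\in\Gamma(A\oplus E)$, we have
\begin{equation}\label{eq:factor}
\tfrac12 I(\pi_E\sigma,\pi_E\rho)=\langle D_+\sigma,D_+\rho\rangle-\langle D_-\sigma,D_-\rho\rangle .
\end{equation}
The same identity holds on $\Gamma(E\oplus B)$ with $\tilde D_\pm$ in place of $D_\pm$.
\end{lemma}

\begin{proof}
Let $\sigma=a+s$ with $a\in\Gamma(A)$ and $s\in\Gamma(E)$. Applying \eqref{eq:stokes} to $s$ gives
\[
\|\nabla's\|^2+\|\beta s\|^2=\|\nabla''s\|^2+\|\alpha s\|^2,
\]
and therefore
\[
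\tfrac12I(s)=\|\nabla''s\|^2-\|\beta s\|^2 .
\]
By \eqref{eq:flag} and \eqref{eq:flag2}, we have the orthogonal decompositions
\[
\partial\sigma=D_+\sigma+\beta s,\qquad \db\sigma=D_-\sigma+\nabla''s .
\]
Applying \eqref{eq:stokes} to $\sigma$ now gives
\[
\|D_+\sigma\|^2+\|\beta s\|^2=\|D_-\sigma\|^2+\|\nabla''s\|^2 .
\]
This is \eqref{eq:factor} for $\rho=\sigma$, and polarization yields the general case. The last claim follows by passing to the mirror flag.
\end{proof}

\begin{remark}
In operator form, \eqref{eq:factor} reads $\frac12\pi_E^*L\pi_E=D_+^*D_+-D_-^*D_-$. It is our substitute for the factorization of \cite{LeWa21}. For the flag of Proposition~\ref{prop:flag} and $T\sigma=\sum_{j\geq1}\lambda^js_j$, the equation $D_-\sigma=0$ is the recursion $\nabla''s_{j+1}=-\phi''s_j$.

The link can be seen directly for the identity map $u$ of $S^2$, with $A=\C u_{\bar z}$, $E=\C u$ and $B=\C u_z$. In the cylindrical coordinate $z=x+i\theta$, the potential is $2\sech^2x$. In the unit frame $u_{\bar z}/|u_{\bar z}|$ of $A$, the operator $2\partial_{\bar z}$ acts as $\partial_x+i\partial_\theta-\tanh x$. On functions of $x$ alone this is, up to sign, one of the two Darboux operators of \cite{LeWa21}.
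\end{remark}

\subsection{Positive and negative subspaces}

We define the following subspaces of $\Gamma(E)$:
\[
\mathcal P=\pi_E(\ker D_-),\qquad \mathcal N=\pi_E(\ker D_+),\qquad \mathcal K=\pi_E(\ker D_+\cap\ker D_-).
\]
The spaces $\tilde{\mathcal P}$, $\tilde{\mathcal N}$ and $\tilde{\mathcal K}$ are defined in the same way from $\tilde D_\pm$.

\begin{lemma}\label{lem:signs}
\begin{enumerate}
\item[(i)] We have $I\geq0$ on $\mathcal P$, and $\mathcal P\cap\ker L=\mathcal K$.
\item[(ii)] We have $I(s)<0$ for every $s\in\mathcal N\setminus\mathcal K$.
\item[(iii)] The same statements hold for $\tilde{\mathcal P}$, $\tilde{\mathcal N}$ and $\tilde{\mathcal K}$, and
\begin{equation}\label{eq:kernels}
\dim\mathcal K+\dim\tilde{\mathcal K}\leq\nul L+N .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Taking $\rho\in\Gamma(E)$ arbitrary in \eqref{eq:factor} shows that $\mathcal K\subset\ker L$. If $s=\pi_E\sigma$ with $D_-\sigma=0$, then $I(s)=2\|D_+\sigma\|^2\geq0$. If in addition $s\in\ker L$, then $D_+\sigma=0$, so that $s\in\mathcal K$. This proves (i).

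If $s=\pi_E\sigma$ with $D_+\sigma=0$, then $I(s)=-2\|D_-\sigma\|^2$. This is negative unless $s\in\mathcal K$, which proves (ii).

The mirror flag gives the same statements for the other three spaces. Since $\mathcal K$ and $\tilde{\mathcal K}$ lie in $\ker L$, it remains to prove that $\dim(\mathcal K\cap\tilde{\mathcal K})\leq N$. Let $s$ belong to this intersection. There exist $a\in\Gamma(A)$ and $b\in\Gamma(B)$ such that $D_-(a+s)=0$ and $\tilde D_+(s+b)=0$. Set $\sigma=a+s+b$. Since $\db b\perp A$ and $\db a$ takes values in $A$, we have
\[
\pi_A\db\sigma=D_-(a+s)=0,\qquad \pi_{E\oplus B}\db\sigma=\tilde D_+(s+b)=0 .
\]
Hence $\sigma:\Sigma\to\C^N$ is holomorphic, and so constant. Thus $s$ lies in the image under $\pi_E$ of the constant sections, which has dimension at most $N$.
\end{proof}

\subsection{Counting dimensions}

\begin{proof}[Proof of Proposition~\ref{prop:inertia}]
A section $s$ belongs to $\mathcal P$ exactly when the equation $\db a=-\alpha s$ has a solution $a\in\Gamma(A)$. Hence $\mathcal P$ is the kernel of a linear map from $\Gamma(E)$ to the cokernel of $\db$ on $A$, and $\codim\mathcal P\leq h^1(A)$. Lemmas~\ref{lem:sylvester} and~\ref{lem:signs} give
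\begin{equation}\label{eq:up}
\ind L\leq h^1(A)-\nul L+\dim\mathcal K .
\end{equation}
As $\mathcal K\subset\ker L$, the upper bound in \eqref{eq:bounds1} follows.

For the remaining statements, we may assume that $A$ and $B$ have no nonzero constant sections. Indeed, let $A_0,B_0\subset\C^N$ be their spaces of constant sections. Removing $A_0$ from $A$ and $B_0$ from $B$ gives a flag in $(A_0\oplus B_0)^\perp$ with the same $E$, $\nabla$, $\alpha$ and $\beta$. The integer $N$ does not increase, so \eqref{eq:bounds2} can only become stronger. The domain of $\delta$ loses only the summand $B_0$, on which $\delta$ vanishes, so its rank is unchanged.

Let $r_A$ and $r_B$ be the ranks of $A$ and $B$, and set
\[
e_A=\frac1{2\pi}\int_\Sigma|\alpha|^2,\qquad e_B=\frac1{2\pi}\int_\Sigma|\beta|^2 .
\]
Then $r_A+r_B=N-r$ and $e_A+e_B=e$. The second fundamental form of $A$ is $\pi_E\partial|_A$, which is minus the adjoint of $\alpha$. Hence $\deg A=-e_A$ by \eqref{eq:CW}.

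\smallskip
\emph{Upper bound.} Since $h^0(A)=0$, the formula \eqref{eq:RR} gives $h^1(A)=e_A+(g-1)r_A$. We add \eqref{eq:up} to its mirror image and use \eqref{eq:kernels}:
\begin{align*}
2\ind L&\leq e+(g-1)(N-r)-2\nul L+\dim\mathcal K+\dim\tilde{\mathcal K}\\
&\leq e+r+(N-r)g-\nul L .
\end{align*}

\smallskip
\emph{Lower bound.} Identify $\C^N/A$ with $E\oplus B$, and $\C^N/(A\oplus E)$ with $B$. The Cauchy--Riemann operator of $\C^N/A$ is then $\tilde D_+$, so that $\ker\tilde D_+=H^0(\Sigma,\C^N/A)$. An element $\sigma$ of this space differs from a local holomorphic lift by a section of $A$. Since $\partial A\perp B$, we get $\delta\sigma=\tilde D_-\sigma$.

The projection $\pi_E$ is injective on $\ker\tilde D_+$. Indeed, if $b\in\Gamma(B)$ and $\tilde D_+b=0$, then $\db b=0$ by \eqref{eq:flag2}, so $b$ is constant and therefore zero. Consequently, $\pi_E$ maps $H^0(\Sigma,\C^N/A)$ isomorphically onto $\tilde{\mathcal N}$, and $\ker\delta$ onto $\tilde{\mathcal K}$.

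By Lemma~\ref{lem:signs}, the form $I$ is negative definite on any complement of $\tilde{\mathcal K}$ in $\tilde{\mathcal N}$. Using \eqref{eq:RR} once more, we obtain
\begin{equation}\label{eq:low}
\ind L\geq\rank\delta=h^0(\C^N/A)-\dim\tilde{\mathcal K}\geq e_A+(1-g)(N-r_A)-\dim\tilde{\mathcal K}.
\end{equation}
This completes \eqref{eq:bounds1}. Let $\tilde\delta$ be the map \eqref{eq:delta} of the mirror flag. We add \eqref{eq:low} to its mirror image and use \eqref{eq:kernels}:
\begin{equation}\label{eq:chain}
\begin{aligned}
2\ind L\geq\rank\delta+\rank\tilde\delta&\geq e+(1-g)(N+r)-\nul L-N\\
&=e+r-(N+r)g-\nul L .
\end{aligned}
\end{equation}
This completes \eqref{eq:bounds2}.

When $g=0$, the two bounds in \eqref{eq:bounds2} coincide, so \eqref{eq:chain} is a chain of equalities. Each of the two ranks is at most $\ind L$, hence both are equal to it.
\end{proof}

\section{Index of Harmonic Spheres and of Minimal Surfaces}\label{sec:proofs}

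We now apply Proposition~\ref{prop:inertia} to each of our operators, starting with the energy index.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:flag} to the first system of Section~\ref{sec:systems}. The operator of the resulting flag is the Jacobi operator of $u$, with $r=\dim M$ and $\tr\mathcal V=\Ric(du,du)$. The case $g=0$ of Proposition~\ref{prop:inertia} gives both claims.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
(i) On $S^{2m}$, the Ricci tensor is $2m-1$ times the metric. Hence \eqref{eq:main} reads
\[
2\ind(u)+\nul(u)=2m+4d(2m-1),
\]
which is the stated formula. It remains to show that $\ind(u)\leq(m-1)(4d-m)$.

We use Calabi's theorem \cite{Ca67}. It states that the derivatives $\partial_{\bar z}^ju$, $j\geq1$, generate a smooth isotropic subbundle $F$ of rank $m$, with
\[
\C^{2m+1}=F\oplus\C u\oplus\bar F,\qquad \db F\subset F,\qquad \partial F\subset F\oplus\C u .
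\]
This is a flag, and $\deg F=-\frac1{2\pi}\|\db u\|^2=-2d$ by \eqref{eq:CW}.

The Hessian of the energy is $\|\nabla s\|^2-\|s\wedge du\|^2$, acting on sections of $F\oplus\bar F$. The connection preserves $F$ and $\bar F$, and we have $u_{\bar z}\in F$ and $u_z\in\bar F$. The Hessian therefore splits into two complex conjugate blocks, and $\ind(u)$ is twice the index of the block on $F$.

In $\Lambda^2\C^{2m+1}$, the bundles $A=\Lambda^2F$, $E=F\wedge u$ and $B=(A\oplus E)^\perp$ satisfy \eqref{eq:flag}. For $s\in\Gamma(F)$, we have $d(s\wedge u)=\nabla s\wedge u+s\wedge du$, and the last term is orthogonal to $E$. So the operator of this flag is the block on $F$.

A constant section of $F$ is orthogonal to $u$, and hence vanishes because $u$ is linearly full. By contraction with constant covectors, the same holds for $\Lambda^2F$. Thus $h^0(A)=0$, and \eqref{eq:bounds1} together with \eqref{eq:RR} yields
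\[
\tfrac12\ind(u)\leq h^1(\Lambda^2F)=2d(m-1)-\tfrac12m(m-1).
\]

(ii) Normalize the holomorphic sectional curvature to be $4$. Then the Ricci tensor is $6$ times the metric, and a line has energy $\pi$. Hence \eqref{eq:main} reads $2\ind(u)+\nul(u)=4+6\mathcal E$. Lemaire and Wood proved that the harmonic maps near $u$ form a manifold of real dimension $2\mathcal E+8$ \cite{LeWo96}, and that every Jacobi field along $u$ is tangent to it \cite{LeWo02}. So $\nul(u)=2\mathcal E+8$, and the claim follows.
\end{proof}

We turn to the spectral index. The examples which realize all its values are built from multi-solitons.

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
Apply Propositions~\ref{prop:flag} and~\ref{prop:inertia} to the second system of Section~\ref{sec:systems}. Here $r=1$ and $e=\frac1{2\pi}\int|du|^2=4d$, which gives the identity.

In particular, $\nul_S(u)=2m+1$ is odd and $\ind_S(u)=2d-m$. The components of $u$ lie in the kernel and span a space of dimension at least $3$, so $m\geq1$. A theorem of Kotani \cite{Ko97}, in the form used in \cite{Ka21}, states that $\nul_S(u)^2\leq8d+1$. This is the inequality $m(m+1)/2\leq d$.

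Conversely, assume that $m\geq1$ and $m(m+1)/2\leq d$. Choose integers $0<k_1<\dots<k_m$ with sum $d$. Let $-\partial_x^2-U$ be a reflectionless Schr\"odinger operator on $\R$ whose negative eigenvalues are the $-k_j^2$; the function $U$ is an $m$-soliton profile of the Korteweg--de Vries equation. Let $\psi_j$ be the real normalized eigenfunctions, and let $\psi_0$ be a Jost solution at zero energy, which is real. The classical formulas for reflectionless potentials (see \cite{DeTr79}) give
\[
U=4\sum_{j=1}^mk_j\psi_j^2,\qquad \psi_0^2+\sum_{j=1}^m\frac2{k_j}\psi_j^2=1 .
\]
On the cylinder $\R\times\R/2\pi\mathbb Z$, define
\[
u(x,\theta)=\left(\psi_0(x),\ \sqrt{2/k_1}\,\psi_1(x)e^{ik_1\theta},\ \dots,\ \sqrt{2/k_m}\,\psi_m(x)e^{ik_m\theta}\right)\in\R\times\C^m .
\]
Then $|u|=1$ and $-\Delta u=Uu$. Hence $u$ is a harmonic map to $S^{2m}$, with $|du|^2=U$ and $\int|du|^2=8\pi d$. Having finite energy, it extends smoothly to $S^2$ \cite{SaUh81}.

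Points have zero capacity, so $\ind_S(u)$ may be computed on the cylinder. On the Fourier mode $e^{i\nu\theta}$, the operator $-\partial_x^2+\nu^2-U$ has one negative eigenvalue for each $k_j>|\nu|$. Therefore $\ind_S(u)=\sum_j(2k_j-1)=2d-m$.
\end{proof}

For minimal surfaces, the Gauss map provides a flag in every genus.

\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
By the theorem of Chern and Osserman \cite{ChOs67}, the surface is conformal to a closed Riemann surface $\Sigma$ minus finitely many points, and the line bundle $A=\C X_z$ extends to a holomorphic subbundle of $\Sigma\times\C^n$. Let $B=\bar A$, and let $E=(A\oplus B)^\perp$ be the complexified normal bundle. The relations $X_z\cdot X_z=0$ and $X_{zz}\cdot X_z=0$ say that $A\perp B$ and $\partial A\perp B$. We thus have a flag, with $N=n$ and $r=n-2$.

For a normal field $s$, the form $\alpha s+\beta s$ is the tangential part of $ds$. Hence $I$ is the second variation of area. Sections supported away from the punctures are dense in $H^1$, and bounded solutions of $Ls=0$ extend smoothly across the punctures. Therefore $\ind(X)=\ind L$ and $\nul(X)=\nul L$.

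In the induced metric, $\tr\mathcal V$ is the squared norm of the second fundamental form, which equals $2|K|$. Hence $e=2\tau$. Complex conjugation exchanges $\alpha$ and $\beta$, so $\deg A=-\tau<0$ and $h^1(A)=\tau+g-1$. Now \eqref{eq:upper} and \eqref{eq:two-sided} follow from \eqref{eq:bounds1} and \eqref{eq:bounds2}.

It remains to compute $\delta$ when $n=3$ and $g=0$. By the Weierstrass representation, $A$ is spanned by $(p_2^2-p_1^2,\ i(p_1^2+p_2^2),\ 2p_1p_2)$. We identify $\C^3$ with the traceless matrices by
\[
(x_1,x_2,x_3)\longmapsto\begin{pmatrix}x_3&x_1+ix_2\\x_1-ix_2&-x_3\end{pmatrix},
\]
and we let $v$ be the column vector with entries $p_1,p_2$. The bundle $A\oplus E$ is the annihilator of $A$ for the bilinear product of $\C^3$, which becomes half of the trace form. A direct computation then gives
\[
A=\{S:Sv=0\},\qquad A\oplus E=\{S:\det(Sv,v)=0\}.
\]
The vector $v$ is a nowhere vanishing section of $\mathcal O(d)\oplus\mathcal O(d)$, and $S\mapsto Sv$ identifies $\C^3/A$ with this bundle. The holomorphic sections of $\C^3/A$ are thus the pairs $f=(f_1,f_2)$ of polynomials of degree at most $d$.

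Let $S$ be a local holomorphic lift of $f$, so that $Sv=f$. The class of $S'$ modulo $A\oplus E$ is represented by $\det(S'v,v)$. Since $S$ is traceless, $\det(Sv',v)=-\det(v',Sv)$. Therefore
\[
\det(S'v,v)=\det(f',v)-\det(Sv',v)=\det(f',v)+\det(v',f).
\]
The right-hand side is \eqref{eq:wronski}. By Proposition~\ref{prop:inertia}, the rank of this map is $\ind(X)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba75} J.~L.~M. Barbosa. On minimal immersions of $S^2$ into $S^{2m}$. \emph{Trans. Amer. Math. Soc.} 210 (1975).

\bibitem{BuRaSa87} F.~Burstall, J.~Rawnsley and S.~Salamon. Stable harmonic $2$-spheres in symmetric spaces. \emph{Bull. Amer. Math. Soc.} 16 (1987).

\bibitem{Ca67} E.~Calabi. Minimal immersions of surfaces in Euclidean spheres. \emph{J. Differential Geom.} 1 (1967).

\bibitem{ChOs67} S.-S. Chern and R.~Osserman. Complete minimal surfaces in Euclidean $n$-space. \emph{J. Analyse Math.} 19 (1967).

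\bibitem{ChMa23} O.~Chodosh and D.~Maximo. On the topology and index of minimal surfaces II. \emph{J. Differential Geom.} 123 (2023).

\bibitem{DeTr79} P.~Deift and E.~Trubowitz. Inverse scattering on the line. \emph{Comm. Pure Appl. Math.} 32 (1979).

\bibitem{EeWo83} J.~Eells and J.~C. Wood. Harmonic maps from surfaces to complex projective spaces. \emph{Adv. Math.} 49 (1983).

\bibitem{Ej83} N.~Ejiri. The index of minimal immersions of $S^2$ into $S^{2n}$. \emph{Math. Z.} 184 (1983).

\bibitem{Ej98} N.~Ejiri. The boundary of the space of full harmonic maps of $S^2$ into $S^{2m}(1)$ and extra eigenfunctions. \emph{Japan. J. Math.} 24 (1998).

\bibitem{EjKo93} N.~Ejiri and M.~Kotani. Index and flat ends of minimal surfaces. \emph{Tokyo J. Math.} 16 (1993).

\bibitem{EjMi08} N.~Ejiri and M.~Micallef. Comparison between second variation of area and second variation of energy of a minimal surface. \emph{Adv. Calc. Var.} 1 (2008).

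\bibitem{ErWo83} S.~Erdem and J.~C. Wood. On the construction of harmonic maps into a Grassmannian. \emph{J. London Math. Soc.} 28 (1983).

\bibitem{Fe12} L.~Fern\'andez. The dimension and structure of the space of harmonic $2$-spheres in the $m$-dimensional sphere. \emph{Ann. of Math.} 175 (2012).

\bibitem{Fi85} D.~Fischer-Colbrie. On complete minimal surfaces with finite Morse index in three-manifolds. \emph{Invent. Math.} 82 (1985).

\bibitem{Ka21} M.~Karpukhin. Index of minimal spheres and isoperimetric eigenvalue inequalities. \emph{Invent. Math.} 223 (2021).

\bibitem{KNPP21} M.~Karpukhin, N.~Nadirashvili, A.~V. Penskoi and I.~Polterovich. An isoperimetric inequality for Laplace eigenvalues on the sphere. \emph{J. Differential Geom.} 118 (2021).

\bibitem{Ko97} M.~Kotani. Harmonic $2$-spheres with $r$ pairs of extra eigenfunctions. \emph{Proc. Amer. Math. Soc.} 125 (1997).

\bibitem{LeWa21} S.~Le Coz and Z.~Wang. Stability of the multi-solitons of the modified Korteweg--de Vries equation. \emph{Nonlinearity} 34 (2021).

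\bibitem{LeWo96} L.~Lemaire and J.~C. Wood. On the space of harmonic $2$-spheres in $\C P^2$. \emph{Internat. J. Math.} 7 (1996).

\bibitem{LeWo02} L.~Lemaire and J.~C. Wood. Jacobi fields along harmonic $2$-spheres in $\C P^2$ are integrable. \emph{J. London Math. Soc.} 66 (2002).

\bibitem{Mi84} M.~Micallef. Stable minimal surfaces in Euclidean space. \emph{J. Differential Geom.} 19 (1984).

\bibitem{MiMo88} M.~Micallef and J.~D. Moore. Minimal two-spheres and the topology of manifolds with positive curvature on totally isotropic two-planes. \emph{Ann. of Math.} 127 (1988).

\bibitem{MoRo91} S.~Montiel and A.~Ros. Schr\"odinger operators associated to a holomorphic map. In \emph{Global Differential Geometry and Global Analysis}, Lecture Notes in Math. 1481, Springer, 1991.

\bibitem{MoUr97} S.~Montiel and F.~Urbano. Second variation of superminimal surfaces into self-dual Einstein four-manifolds. \emph{Trans. Amer. Math. Soc.} 349 (1997).

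\bibitem{Na93} S.~Nayatani. Morse index and Gauss maps of complete minimal surfaces in Euclidean $3$-space. \emph{Comment. Math. Helv.} 68 (1993).

\bibitem{NeLo06} A.~Neves and O.~Lopes. Orbital stability of double solitons for the Benjamin--Ono equation. \emph{Comm. Math. Phys.} 262 (2006).

\bibitem{Ol20} J.~Oliver. On the index of harmonic maps from surfaces to complex projective spaces. \emph{Internat. J. Math.} 31 (2020).

\bibitem{SaUh81} J.~Sacks and K.~Uhlenbeck. The existence of minimal immersions of $2$-spheres. \emph{Ann. of Math.} 113 (1981).

\bibitem{Se89} G.~Segal. Loop groups and harmonic maps. In \emph{Advances in Homotopy Theory}, London Math. Soc. Lecture Note Ser. 139, Cambridge Univ. Press, 1989.

\bibitem{Ty87} J.~Tysk. Eigenvalue estimates with applications to minimal surfaces. \emph{Pacific J. Math.} 128 (1987).

\bibitem{Uh89} K.~Uhlenbeck. Harmonic maps into Lie groups (classical solutions of the chiral model). \emph{J. Differential Geom.} 30 (1989).

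\end{thebibliography}

\end{document}
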